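\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cM}{\mathcal M}
\newcommand{\T}{\mathsf T}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\title[Collisions for the energy critical wave equation]{A uniform bound on the number of collisions for the energy critical focusing wave equation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
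\maketitle

\section{Introduction}

This paper is about large solutions, with no symmetry, of the energy critical wave equation
\begin{equation}\tag{CP}
\dd_t^2u-\Delta u=u^5,\quad (t,x)\in I\times\R^3,\qquad
\vec u=(u,\dd_tu)\in\cH=\dot H^1\times L^2 .
\end{equation}
The energy $E=\int\frac12|\nabla_{t,x}u|^2-\frac16u^6$ is conserved. We say that $u$ is \emph{bounded by $A$} if $\sup_I\|\vec u(t)\|_\cH\le A$. The finite energy solutions of $-\Delta Q=Q^5$ include $W=(1+|x|^2/3)^{-1/2}$ and infinitely many sign-changing ones \cite{Di}. Their Lorentz transforms $Q_\ell$, with velocity $|\ell|<1$, are the \emph{solitary waves}.

Kenig and Merle \cite{KM} proved that solutions with $E<E(W,0)$ and $\|\nabla u(0)\|_2<\|\nabla W\|_2$ scatter. Their result is uniform: the $L^8_{t,x}$ norm is bounded in terms of the distance to the threshold alone. Such a solution can therefore concentrate only a bounded number of times in its whole life.

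Above the threshold, the main question has been the resolution of a bounded solution into solitary waves and radiation at the end of its life. For radial solutions this is due to Duyckaerts, Kenig and Merle \cite{DKM} (see Jendrej and Lawrie \cite{JL} for higher dimensions). Shen \cite{Sh} gave a quantitative radial version, with finitely many collision periods. Without symmetry, Duyckaerts, Jia, Kenig and Merle \cite{DJKM} obtained the resolution along one sequence of times. Very recently Chen, Holmer and Shen \cite{CHS2} obtained it, for global solutions, along a subsequence of every sequence of times, and proved the rigidity conjecture of \cite{DKMc} in dimension three. They also showed that the shapes of the solitary waves need not converge \cite{CHS1}.

These nonradial results describe one solution after an unspecified time. They put no limit on what happens earlier, for instance on how often a given amount of energy can form solitary waves, destroy them and form them again. We prove that there is such a limit. This extends the uniform statement of \cite{KM} to all energies.

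A \emph{frame} is a point $p=(t,x,\la)\in I\times\R^3\times(0,\infty)$. Frames carry the hyperbolic metric $\la^{-2}(dt^2+dx^2+d\la^2)$. The solution seen in the frame $p$ is
\[
\vec u[p]=\big(\la^{1/2}u(t,x+\la\,\cdot),\ \la^{3/2}\dd_tu(t,x+\la\,\cdot)\big).
\]
Let $\cS_A$ be the set of Cauchy data of solitary waves, including $0$, with norm at most $A$. The norm $\|(f,g)\|_w=\|\langle x\rangle^{-2}f\|_{L^2}+\|\langle x\rangle^{-1}g\|_{H^{-1}}$ induces the weak topology on bounded subsets of $\cH$. We call $p$ \emph{$\eps$-active} if $\operatorname{dist}_w(\vec u[p],\cS_A)\ge\eps$.

\begin{thm}\label{main}
For all $A,\eps>0$ there is $C(A,\eps)$ with the following property. If $u$ is a solution of (CP) bounded by $A$, on any interval, then its $\eps$-active frames can be covered by $C(A,\eps)$ hyperbolic balls of radius one.
\end{thm}

Thus, apart from a bounded number of events, the solution is close to zero or to a solitary wave at every time, place and scale.

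To count collisions, let $\|(f,g)\|_*=\|f\|_{L^6}+\||\nabla|^{-1}g\|_{L^6}$. This norm is scale invariant, and free waves tend to zero in it. Define the distance to the decoupled sums of solitary waves by
\[
d(\vec f\,)=\inf\Big\{\Big\|\vec f-\sum_j\vec S_j\Big\|_*+\sum_{i<j}\|S_iS_j\|_{L^3}\Big\},
\]
where the infimum is over finite families $\vec S_j\in\cS_A$ with $\sum\|\vec S_j\|_\cH^2\le A^2$, and $S_j$ is the first component of $\vec S_j$.

\begin{thm}\label{coll}
For all $A,\eps>0$ there are $\delta>0$ and $C$ with the following property. If $u$ is bounded by $A$, and there are times $a_1<b_1<\dots<a_K<b_K$ with $d(\vec u(a_i))\le\delta$ and $d(\vec u(b_i))\ge\eps$ for all $i$, then $K\le C$.
\end{thm}

No assumption is made on the shape, the nondegeneracy or the number of the solitary waves. In Section 7 we deduce a spacetime bound, valid at all energies, which contains the one of \cite{KM} in dimension three. We also deduce resolution at all times in the norm $\|\cdot\|_*$, both for global solutions and at a type II blow-up.

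A sequence of solutions with more and more events need not converge to a solution. In Section 3 we therefore work with weak limits and defect measures, in the spirit of \cite{Lin}. In Section 4 we study limits issued from a point. They have a monotone mass, which is the self-similar Lyapunov functional of \cite{MZ,KM} (see also \cite{ST,DJKM}). For the solutions themselves the monotonicity has errors, which we cannot sum over many scales. We remove this difficulty by showing that the mass can only settle in a closed countable set. The argument is modelled on one for asymptotic pseudotrajectories \cite{Be}.

In Sections 5 and 6 we prove a rigidity theorem: if all the energy follows a straight line, then nothing but solitary waves is seen at any smaller scale. Its first part is a nonradial decay estimate, in the tradition of the channels of energy \cite{DKM,CL}. Its second part combines the Lyapunov functionals of a future and a past cone. The closest earlier argument is the two-ended estimate that \cite{CHS2} uses for a single solution; our proof does not rely on it. In Section 7 a pigeonhole argument reduces Theorem \ref{main} to these results.

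The constants are not effective. Dimension three is used in the analyticity of the nonlinearity and in the estimates near the light cone.

\section{A review of the Cauchy problem and of solitary waves}

Solutions are understood as in \cite[Section 2]{KM}, and differential identities are justified by the approximation procedure given there. We write $e[u]=|\nabla_{t,x}u|^2+u^6$, $L=\dd_t+\dd_r$, and $\nabla^\perp$ for the angular gradient. Constants may depend on $A$.

\begin{rem}[Small solutions]\label{small}
Data of small norm $b$ generate a global solution $z$, called a \emph{small solution of size $b$}, with
\[
\|z\|_{L^8_{t,x}}+\|z\|_{L^5_tL^{10}_x}+\sup_t\|\vec z(t)\|_\cH\lesssim b .
\]
Since $z^5\in L^1_tL^2_x$, the energy inequality gives $\|z(h(x),x)\|_{\dot H^1}\lesssim b$ for every $1$-Lipschitz function $h$. On a spacelike hyperplane it bounds the full gradient in $L^2$. The inequalities of Sobolev and Hardy then apply on these surfaces.
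\end{rem}

\begin{rem}[Finite speed of propagation]\label{fsp}
If $b=\|\nabla_{t,x}u(t_0)\|_{L^2(|x|>R)}$ is small, then in $\{|x|>R+|t-t_0|\}$ the solution $u$ coincides with a small solution of size $O(b)$. To see this, extend the data harmonically into the ball. By using cut-offs, we get similar statements when $\int e[u](t_0)$ is small on a ball or on an annulus. Choosing a good time slice, we find $\delta_0>0$ such that, if $r^{-1}\iint_{B(X,r)}e[u]\le\delta\le\delta_0$ for a spacetime ball, then $u$ coincides in $B(X,r/4)$ with a small solution of size $O(\delta^{1/6})$.
\end{rem}

Stationary solutions are real analytic. The \emph{mass} $m(Q)=E(Q,0)=\frac13\int Q^6$ is at least $m_0=E(W,0)$ if $Q\ne0$. Put $\gamma=(1-|\ell|^2)^{-1/2}$ and $\xi=\gamma(1,\ell)$. We also call $\xi$ the velocity. The wave $Q_\ell$ has energy-momentum $m(Q)\xi$, and $\int Q_\ell^6\,dx=3m(Q)/\gamma$. A finite energy weak solution which is constant in the direction $\xi$ is a solitary wave. It follows that the nonzero elements of $\cS_A$ have norms bounded below and speeds bounded away from $1$, and that $\cS_A$ is weakly compact.

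\begin{rem}[Profile decomposition \cite{Ge,BG}]\label{prof}
Along a subsequence, a bounded sequence in $\cH$ is a sum of translated and rescaled profiles, with orthogonal parameters, and of a remainder. The profiles are weak limits of translates and dilates of the sequence. The remainder is asymptotically small in $\|\cdot\|_*$ if enough profiles are taken. The quantities $\|\cdot\|_\cH^2$ and $\int u^6$ decouple. If all the profiles are solitary waves, then finitely many are nonzero and the remainder tends to $0$ in $\|\cdot\|_*$.
\end{rem}

\begin{lem}\label{sigma}
The set $\Sigma$ of finite sums of masses of stationary solutions is closed and countable.
\end{lem}

\begin{proof}
The profiles of a bounded sequence of stationary solutions are stationary. By Remark \ref{prof}, a limit of masses thus lies in $\Sigma$. Since nonzero masses are at least $m_0$, the set $\Sigma$ is closed.

The functional $E(\cdot,0)$ is a polynomial on $\dot H^1$, and its Hessian at any point is the identity minus a compact operator. By the Lyapunov--Schmidt reduction, its critical points near $Q$ are those of a real analytic function of finitely many variables. By the \L ojasiewicz inequality \cite{Lo}, those close enough to $Q$ have the same energy as $Q$. Since $\dot H^1$ is separable, there are countably many masses.
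\end{proof}

We will use the following result from \cite[Proposition 6.12]{KM}.

\begin{prop}\label{KMprop}
Let $w\in H^1_0(B_1)$, and assume that $t^{-1/2}w(x/t)$ solves (CP) weakly in $\{|x|<t\}$. If
\[
\int_{B_1}\big(w^6+|\nabla w|^2-(y\cdot\nabla w)^2\big)(1-|y|^2)^{-1/2}\,dy<\infty,
\]
then $w=0$.
\end{prop}

\section{Weak limits of solutions}

Let $X=(t,x)$, and let $X\cdot Y=\eta(X,Y)$ be the Minkowski product, of signature $(-,+,+,+)$. We write $\dd u$ for the Minkowski gradient, $\dd_Y$ for the derivative along $Y$, and $u^r(X)=r^{1/2}u(rX)$. The stress-energy tensor of a solution satisfies
\begin{equation}\label{T}
\T=\dd u\otimes\dd u-\eta\big(\tfrac12\dd u\cdot\dd u-\tfrac16u^6\big),\quad
\dv\T=0,\quad \dv(u\,\dd u)=\dd u\cdot\dd u-u^6 .
\end{equation}
Put $\Gamma u=\dd_Xu+u/2$ and $\tau=\sqrt{-X\cdot X}$. In both halves of the cone $|x|<|t|$ we have
\begin{equation}\label{J}
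\dv J=\frac{(\Gamma u)^2}{\tau^3},\qquad\text{where}\quad
J=\frac{\T X}{\tau}+\frac{u\,\dd u}{2\tau}+\frac{u^2X}{4\tau^3}.
\end{equation}
Indeed, \eqref{T} shows that the first two terms have divergence $\Gamma u\,\dd_Xu/\tau^3$, and the third has divergence $u\,\Gamma u/(2\tau^3)$. If $\xi$ is a constant unit timelike vector and $y=X+(\xi\cdot X)\xi$, then \eqref{T} also gives the virial identity
\begin{equation}\label{vir}
\dv\big(\T y+\tfrac12u\,\dd u\big)=(\dd_\xi u)^2 .
\end{equation}

Let $u_n$ be solutions bounded by $A$, defined for large $n$ on any compact subset of an open time interval. We say that $u_n$ converges to the \emph{limit} $\cU=(U,G,\nu)$ if $\vec u_n(t)\rightharpoonup\vec U(t)$ locally uniformly in $t$, and
\[
\dd u_n\otimes\dd u_n\rightharpoonup G,\qquad u_n^6\rightharpoonup\nu
\]
as Radon measures on spacetime. We write $\mu$ for the weak limit of $e[u_n]$. This convergence is metrizable, and every sequence has a convergent subsequence. By a diagonal argument, limits form a compact set, which is stable under translations, dilations $\cU\mapsto\cU^r$, and limits of these.

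The function $U$ is a weak solution, and \eqref{T}--\eqref{vir} pass to the limit. The \emph{defects} $G_d=G-\dd U\otimes\dd U$ and $\nu_d=\nu-U^6$ are nonnegative. The last identity in \eqref{T} also holds for $U$. Hence $\tr_\eta G_d=\nu_d$, and the defect of the stress-energy tensor is
\begin{equation}\label{Td}
\T_d=G_d-\tfrac13\nu_d\,\eta .
\end{equation}

\begin{rem}\label{reg}
Remark \ref{fsp} has the following consequences.
\begin{enumerate}[i)]
\item If $\mu(\overline B(X,r))<\delta_0r$, then $u_n$ is bounded in $L^8$ near $X$, so $\nu_d=0$ near $X$.
\item If $\mu(\overline B(X,r))=o(r)$, $X_n\to X$ and $\la_n\to0$, then $\la_n^{1/2}u_n(X_n+\la_n\cdot)$ converges to the zero limit.
\item If $\mu$ vanishes on an open set, then $\int e[u_n](t)\,dx\to0$ on its compact subsets, uniformly in $t$.
\end{enumerate}
\end{rem}

The \emph{particle} of mass $m>0$ and velocity $\xi$ is given by
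\[
U=0,\qquad \nu=3m\,ds,\qquad G=m(\eta+\xi\otimes\xi)\,ds,\qquad \T=m\,\xi\otimes\xi\,ds,
\]
where $ds$ is proper time on the line $\R\xi$. Its translates will also be called particles.

\begin{lem}\label{part}
Assume that $u_n$ converges on $\R^{1+3}$ to the particle of mass $m$ and velocity $\xi=\gamma(1,\ell)$. After a modification in $\{|x|\ge4\}$, the $u_n$ are solutions on $[-1,1]$, bounded by $A+1$, and
\begin{equation}\label{iso}
\sup_{|t|\le1}\int_{|x-\ell t|>\delta}e[u_n](t)\,dx\to0\qquad\text{for all }\delta>0 .
\end{equation}
Their energy-momentum tends to $m\xi$. Moreover $m\in\Sigma$.
\end{lem}

\begin{proof}
Let $z_n$ be a small solution, of size $o(1)$, whose data agree with those of $u_n$ on $1\le|x|\le8$. For $|t|\le1$ we have $z_n=u_n$ on $2<|x|<7$. Replacing $u_n$ by $z_n$ in $|x|\ge4$ gives the first assertions.

The function $h_n(t)=\|\dd_\xi u_n(t)\|_2^2$ tends to $0$ in $L^1(-1,1)$, so its maximal function tends to $0$ in measure. We can therefore choose $|t_n|\le\frac12$ at which the maximal function tends to $0$ and $\int u_n^6(t_n)\ge3m/\gamma-o(1)$. By \eqref{iso}, the nonzero profiles of $\vec u_n(t_n)$ have scales tending to $0$. By the choice of $t_n$, they are data of weak solutions which are constant along $\xi$, that is, of solitary waves with velocity $\ell$. Let $M\in\Sigma$ be the sum of their masses. The decoupling of $\int u^6$ gives $M\ge m$, and that of the energy gives $\gamma M\le\gamma m$.
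\end{proof}

\begin{prop}\label{dust}
Let $\cU$ be a limit. Let $\xi$ be either a constant unit timelike vector on $\Omega=\R^{1+3}$, or the field $X/\tau$ on $\Omega=\{|x|<t\}$. Assume that, in $\Omega$, $U$ is smooth and $G_d(\xi,\xi)=0$. Then in $\Omega$ the defect is a finite sum of particles, carried by integral lines of $\xi$, with masses in $\Sigma$. Near any point of one of these lines, the dilates of $\cU$ about that point converge to the corresponding particle.
\end{prop}

\begin{proof}
Since $G_d\ge0$, we have $G_d\xi=0$. So $G_d$ is a nonnegative form on $\xi^\perp$ with trace $\nu_d$, and locally $|G_d|\lesssim\nu_d$. As $U$ is smooth, $\dv\T_d=0$. The tensor $\nabla\xi$ is a multiple of $\eta+\xi\otimes\xi$, and by \eqref{Td} its contraction with $\T_d$ is zero. Since $\T_d\xi=-\frac13\nu_d\xi$, we get $\dv(\nu_d\xi)=0$. Thus $\nu_d=3\,ds\otimes\mathfrak m$, for a measure $\mathfrak m$ on the set of integral lines.

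If $X\in\operatorname{supp}\nu_d$, then $\mu(\overline B(X,r))\ge\delta_0r$ for all small $r$, by Remark \ref{reg}. So $\mathfrak m$ has an atom at the line through $X$, whose size $m$ is locally bounded below. Hence the support of the defect is a locally finite union of lines.

Testing $\dv\T_d=0$ against functions which vanish on one of these lines shows that $\T_d$ is a multiple of $\xi\otimes\xi$ there. By \eqref{Td}, the defect on the line is the particle of mass $m$. The last assertion follows, since $U$ is smooth. Then Lemma \ref{part} gives $m\in\Sigma$. In particular $m\ge m_0$, so the bound on $\mu$ allows only finitely many lines.
\end{proof}

\section{Limits issued from a point; monotonicity of the mass}

Let $\cX$ be the set of limits on $t>0$ for which $\mu=0$ in $\{|x|>t\}$. It is compact and invariant under dilations. We write $\sigma=t-|x|$. We first show that nothing nonlinear happens on the cone. In this section test functions may be cut off in $\{|x|>t\}$ at a cost $o(1)$.

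\begin{lem}\label{null}
Assume that $u_n\to\cU\in\cX$, $\la_n\to0$, and $X_n\to(t_0,x_0)$ with $|x_0|\ge t_0>0$. Then $\vec u_n[X_n,\la_n]\rightharpoonup0$.
\end{lem}

\begin{proof}
By Remark \ref{reg} we may assume that $x_0=t_0\omega$ with $|\omega|=1$. Let $k=(1,\omega)$ and $q=t-x\cdot\omega$, so that $\T(\dd q,\dd q)=(\dd_ku)^2$. Fix $R>0$. Let $\chi_n$ be smooth and convex, with $\int\chi_n''=1$, such that $\chi_n(q)=0$ for $q\ge q(X_n)+2R\la_n$ and $\chi_n''\ge(5R\la_n)^{-1}$ for $|q-q(X_n)|\le R\la_n$. Let $0\le\psi\in C_0^\infty(0,\infty)$ equal $1$ near $t_0$.

Test $\dv\T=0$ against the vector fields $\psi(t)\chi_n'(q)\,\dd q$ and $\psi'(t)\chi_n(q)\,\dd t$, and subtract. We obtain, with a fixed cut-off outside the cone,
\[
\iint\psi\,\chi_n''(q)\,(\dd_ku_n)^2=\iint\psi''\chi_n(q)\,\T^{00}[u_n]+o(1).
\]
On the cone $q\ge0$, and $q(X_n)\to0$. So $\chi_n(q)\to0$ uniformly on $\operatorname{supp}\mu$, and the right side tends to $0$.

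Thus any weak limit $V$ of $\la_n^{1/2}u_n(X_n+\la_n\cdot)$ satisfies $\dd_kV=0$. On almost every plane orthogonal to $\omega$, the function $V(0)$ then solves $-\Delta V=V^5$, with $\nabla V\in L^2(\R^2)$ and $V\in L^6(\R^2)$. The Pohozaev identity in two dimensions gives $V=0$.
\end{proof}

\begin{lem}\label{layer}
Let $u_n\to\cU\in\cX$ and $0<\kappa\le\frac12$. On $\{1\le t\le2,\ \sigma\le\kappa\}$ we have, uniformly in $\cU$,
\[
\iint U^2\lesssim\kappa^2,\qquad
\limsup_n\iint|Lu_n|^2+|\nabla^\perp u_n|^2+u_n^6\lesssim\kappa .
\]
\end{lem}

\begin{proof}
The first bound holds, also for $\frac12\le t\le3$, because $U$ vanishes outside the cone and $\|\nabla U(t)\|_2\le A$.

We claim that for each $\eps>0$ there is $\kappa_0$, independent of the sequence, such that for large $n$
\[
\sup_{1/2\le t\le3}\|u_n(t)\|_{L^6(-1\le\sigma\le\kappa_0)}\le\eps .
\]
If not, a diagonal sequence converges to an element of $\cX$, and has $L^6$ norm at least $\eps$ on such shells with $\kappa_0\to0$. By Remark \ref{prof}, a nonzero profile concentrates on or outside the cone. This contradicts Lemma \ref{null}.

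On a sphere $|x|=r$ in this shell, the trace inequality gives $\int u_n^4\lesssim\eps^3$. For $\eps$ small, the Gagliardo--Nirenberg inequality on the sphere then gives
\begin{equation}\label{GN}
\int_{|x|=r}u_n^6\le C\int_{|x|=r}u_n^4\int_{|x|=r}\big(|\nabla^\perp u_n|^2+u_n^2\big)\le\frac12\int_{|x|=r}\big(|\nabla^\perp u_n|^2+u_n^2\big).
\end{equation}
We may assume that $2\kappa\le\kappa_0$. Choose $\chi(\sigma)$ with $0\le\chi'\le1$, $\chi'=1$ for $\sigma\le\kappa$, and $\chi=0$ for $\sigma\ge2\kappa$. Let $0\le\psi\in C_0^\infty(\frac12,3)$ equal $1$ on $[1,2]$. Conservation of energy gives
\[
\iint\psi\chi'\,\T(\dd_t,L)=-\iint\psi'\chi\,\T^{00}+o(1)=O(\kappa)+o(1).
\]
Since $\T(\dd_t,L)=\frac12|Lu|^2+\frac12|\nabla^\perp u|^2-\frac16u^6$, the lemma follows from \eqref{GN}.
\end{proof}

Fix a smooth $\psi$, positive on $(1,2)$ and zero elsewhere, with $\int\psi=1$. Let $\Psi(t)=\int_0^t\psi$. The \emph{mass} of $\cU\in\cX$ is
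\[
\cM(\cU)=-\iint_{|x|<t}\psi(t)\,J^0,\qquad
-J^0=\frac{\sigma\T^{00}+|x|\T(\dd_t,L)}{\tau}+\frac{U\dd_tU}{2\tau}-\frac{tU^2}{4\tau^3}.
\]
Let $\cM_\kappa$ be the same integral with a smooth cut-off which removes $\{\sigma\le\kappa\}$ and equals $1$ for $\sigma\ge2\kappa$. It is defined and continuous on all solutions and limits. A particle through the origin has $\cM=m$.

\begin{prop}\label{mass}
\begin{enumerate}[i)]
\item $|\cM-\cM_\kappa|\lesssim\kappa^{1/2}$ on $\cX$. In particular $\cM$ is continuous and bounded.
\item The function $r\mapsto\cM(\cU^r)$ is nonincreasing.
\item If it is constant, then $U=0$, and in $\{|x|<t\}$ the limit $\cU$ is a finite sum of particles on rays from the origin.
\item $\lim_{r\to\infty}\cM(\cU^r)\in\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
For $0\le\delta\le1$, let $J_\delta$ be the current \eqref{J} with its vertex moved to $(-\delta,0)$. This replaces $t,\sigma$ by $t+\delta,\sigma+\delta$ in the formula for $J^0$, and now $\tau\approx(\sigma+\delta)^{1/2}$ for $t\approx1$. We apply Lemma \ref{layer} on dyadic shells in $\sigma$. It shows that $\{\sigma\le\kappa\}$ contributes $O((\kappa+\delta)^{1/2})$ to $\iint\psi|J_\delta^0|$. With $\delta=0$ this is i).

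For $r_1<r_2$, test \eqref{J} for $J_\delta$ against $\varphi(t)=\Psi(t/r_1)-\Psi(t/r_2)\ge0$, and let $\delta\to0$. The previous bound and Fatou's lemma give
\[
\cM(\cU^{r_1})-\cM(\cU^{r_2})\ge\iint_{|x|<t}\varphi\,\tau^{-3}\big((\Gamma U)^2+G_d(X,X)\big).
\]
This proves ii). If the mass is constant, then $\Gamma U=0$ and $G_d(X,X)=0$ in the open cone. So $U=t^{-1/2}w(x/t)$ with $w\in H^1_0(B_1)$. We have $|\nabla w|^2-(y\cdot\nabla w)^2=|\nabla^\perp w|^2+(1-|y|^2)(\dd_rw)^2$, so Lemma \ref{layer} gives the hypothesis of Proposition \ref{KMprop}. Hence $U=0$, and Proposition \ref{dust} gives iii), with $\cM(\cU)\in\Sigma$. Finally, iii) applies to any limit point of $\cU^r$ as $r\to\infty$, which gives iv).
\end{proof}

The next result transfers the monotonicity to solutions, over an arbitrarily long range of scales.

\begin{prop}\label{neck}
Let $u_n$ be defined on $[0,b_n]$, with $\int_{a_n<|x|<b_n}e[u_n](0)\to0$. Assume that $a_n\ll r_n\le r_n'\ll b_n$, $u_n^{r_n}\to\cU$ and $u_n^{r_n'}\to\cU'$. Then $\cU,\cU'\in\cX$ and $\cM(\cU')\le\cM(\cU)$.
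\end{prop}

\begin{proof}
By Remark \ref{fsp}, all limits at scales in $[r_n,r_n']$ belong to $\cX$. Assume that $\cM(\cU)<\cM(\cU')$. By Lemma \ref{sigma}, there is an interval $[c-2\delta,c+2\delta]$ between these two numbers which does not meet $\Sigma$. Fix $\kappa$ with $|\cM-\cM_\kappa|\le\delta$ on $\cX$.

Let $\rho_n$ be the largest $\rho\in[r_n,r_n']$ with $\cM_\kappa(u_n^\rho)=c$. Along a subsequence, $u_n^{\rho_n}\to\cU''$ and $\cM(\cU'')\le c+\delta$. If $r_n'/\rho_n$ has a bounded subsequence, Proposition \ref{mass} ii) gives $\cM(\cU')\le c+\delta$, which is false. So $r_n'/\rho_n\to\infty$, and then $\cM((\cU'')^r)\ge c-\delta$ for all $r\ge1$. The limit of $\cM((\cU'')^r)$ as $r\to\infty$ thus lies in $[c-\delta,c+\delta]$. This contradicts Proposition \ref{mass} iv).
\end{proof}

\section{Rigidity Theorem. Part 1: Decay near the light cone}

This section and the next are devoted to the following result.

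\begin{thm}\label{rigid}
Assume that $u_n$ converges on $\R^{1+3}$ to the particle of mass $m$ and velocity $\xi=\gamma(1,\ell)$ through the origin. Let $\la_n\to0$. Then every limit of $u_n^{\la_n}$ satisfies $G(\xi,\xi)=0$. In particular, its function $U$ is a solitary wave, possibly zero.
\end{thm}

We modify $u_n$ as in Lemma \ref{part}. Constants may now also depend on $\ell$. Let $\ell_1=(1+|\ell|)/2$, and let $\epsilon>0$ be a small number to be chosen. Let $r_n$ be the infimum of the $r>0$ such that
\begin{equation}\label{conf}
\int_{|x|>\ell_1\rho}|\nabla_{t,x}u_n(t)|^2\,dx\le\epsilon^2\qquad\text{whenever } r\le\rho\le1,\ |t|\le\rho .
\end{equation}
By \eqref{iso}, $r_n\to0$. Put $\rho_n=\max(r_n,\la_n)$, $T_n=1/\rho_n$ and $v_n=u_n^{\rho_n}$. We may assume that $v_n$ converges to a limit $\cV$ on $\R^{1+3}$. By \eqref{iso},
\begin{equation}\label{norad}
\int_{|x|>\ell_1T_n}|\nabla_{t,x}v_n(\pm T_n)|^2\,dx\to0 .
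\end{equation}
For $\Lambda\ge\Lambda_0=(1-\ell_1)^{-1}$, define
\[
\beta(\Lambda)=\limsup_n\ \sup\big\{\|\nabla_{t,x}v_n(t)\|_{L^2(|x|>|t|-a)}:\ a\ge1,\ \Lambda a\le|t|\le T_n\big\}.
\]
This function is nonincreasing, and $\beta\le\epsilon$ by \eqref{conf}.

\begin{prop}\label{decay}
If $\epsilon$ is small enough, then $\beta(\Lambda)\lesssim\Lambda^{-1/2}$.
\end{prop}

\begin{proof}
Fix a power of two $M_0\ge12\Lambda_0$, and let $\Lambda\ge M_0^2$. In the supremum we may assume that $t=\Lambda a>0$. Rescale so that $a=1$. Write $v$ for the rescaled solution, and $[-T,T]$ for its time interval, so that $T\ge\Lambda$. The terms $o(1)$ below are uniform in $a$.

\emph{Step 1: a test wave.} Let $\Phi$ be the free wave whose data at time $\Lambda$ agree with $\vec v(\Lambda)$ for $|x|>\Lambda-1$. Inside this ball we take the harmonic extension for the first component and $0$ for the second. Put $B=\|\vec\Phi\|_\cH$. Then $B$ is at least the norm to be estimated, and $\langle\vec v(\Lambda),\vec\Phi(\Lambda)\rangle_\cH=B^2$. Moreover,
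\begin{equation}\label{static}
\dd_t\Phi=0\quad\text{in }\{|x|+|t-\Lambda|<\Lambda-1\}.
\end{equation}

Finite energy free waves are in one-to-one correspondence with profiles $g\in L^2(\R\times S^2)$, through
\[
\Phi(t,x)=\int_{S^2}g(t-x\cdot\omega,\omega)\,d\omega,\qquad \|\vec\Phi\|_\cH=c\|g\|_{L^2}
\]
(see \cite{LP}). Let $g_j,\Phi_j$ be the components of degree $j$ in spherical harmonics. The Funk--Hecke formula gives $\Phi_j(t,r\omega)=2\pi\int_{-1}^1g_j(t-rz,\omega)P_j(z)\,dz$, with $P_j$ the Legendre polynomial. After mollification in $t$, the coefficient of $r^j$ is a nonzero multiple of $\dd_s^jg_j(t)$. By \eqref{static}, $g_j$ is thus a polynomial of degree at most $j$ in $s$ on the interval $D=(1,2\Lambda-1)$.

Expanding in Legendre polynomials on $D$, we see that any such polynomial $p$ satisfies
\begin{equation}\label{leg}
\sup_D|p|^2\le\frac{(j+1)^2}{|D|}\int_D|p|^2,\qquad
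\int_D(s-1)(2\Lambda-1-s)|p'|^2\le j(j+1)\int_D|p|^2 .
\end{equation}
The same holds for polynomials with values in $L^2(S^2)$.

\emph{Step 2: splitting.} Let $0\le\theta(s)\le1$ be smooth, with $\theta=0$ for $s\le2$ and $\theta=1$ for $s\ge3$. Let $\Phi^-$ and $\Phi^+$ have profiles $\theta g$ and $(1-\theta)g$. Their norms are at most $B$. We have $\Phi^+=0$ for $t-|x|>3$, and $\Phi^-=0$ for $t+|x|<2$. Together with \eqref{static}, this shows that for $t\le\Lambda$ the function $\dd_t\Phi^-$ is supported in $\Omega=\{|t|\le|x|+3\}$.

We claim that, for $1\le M\le\Lambda^{1/2}$ and $|t|\le2M+3$,
\begin{equation}\label{loc}
\|\dd_t\Phi^-(t)\|_{L^2(|x|\le2M)}\lesssim M\Lambda^{-1/2}B .
\end{equation}
In this region $\Phi^-$ only depends on its profile for $s\le4M+3\le\Lambda$. For $j=0$ the claim follows from the first bound in \eqref{leg}. For $j\ge1$ we estimate the angular derivative by the full gradient, and use that $\dd_t\Phi^-$ has profile $\dd_s(\theta g)$. By \eqref{leg},
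\[
j\|\dd_t\Phi_j^-\|_{L^2(|x|\le2M)}\lesssim M\|\nabla\dd_t\Phi_j^-\|_{L^2(|x|\le2M)}
\lesssim M\|\dd_s(\theta g_j)\|_{L^2(s\le\Lambda)}\lesssim \frac{Mj}{\Lambda^{1/2}}\|g_j\|_{L^2}.
\]
Dividing by $j$ and summing the squares gives \eqref{loc}.

\emph{Step 3: a recursive inequality.} For $M_0\le M\le\Lambda^{1/2}$, apply Remark \ref{fsp} at the times $\pm M/4$, outside the radius $M/4-3$. This gives
\begin{equation}\label{str}
\|v\|_{L^5_tL^{10}_x(\Omega\cap\{|x|\ge M\})}\lesssim\beta(M/12)+o(1).
\end{equation}
For any function $f$ we have $\frac d{dt}\langle\vec f,\vec\Phi^\pm\rangle_\cH=\int(\dd_t^2-\Delta)f\;\dd_t\Phi^\pm$.

For $\Phi^+$ we take $f=v$ and integrate over $[\Lambda,T]$. The term at $T$ is $o(1)B$, by \eqref{norad}. By Remark \ref{fsp} at time $\Lambda$, the integral is $\lesssim(\beta(\Lambda/3)^5+o(1))B$.

For $\Phi^-$ we take $f=(1-\zeta)v$ and integrate over $[-T,\Lambda]$. Here $\zeta$ is a fixed cut-off, equal to $1$ on $\Omega\cap\{|x|\le M_0\}$ and supported in $\{|x|\le2M_0,\ |t|\le2M_0+3\}$. The term at $-T$ is again $o(1)B$. The terms with derivatives of $\zeta$ are bounded in $L^1_tL^2_x$, so they contribute $O(\Lambda^{-1/2}B)$ by \eqref{loc}. We estimate $(1-\zeta)v^5$ on the dyadic pieces $\Omega\cap\{M\le|x|\le2M\}$, $M\le\Lambda^{1/2}$, by \eqref{loc} and \eqref{str}. On the rest of $\Omega$ we use \eqref{str} with the largest of these $M$, and $\|\dd_t\Phi^-\|_2\le B$.

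Adding the two pairings and dividing by $B$, we find
\[
\beta(\Lambda)\le C_1\Lambda^{-1/2}\Big(1+\sum_{M_0\le M\le\Lambda^{1/2}}M\,\beta(M/12)^5\Big),
\]
where $M$ is dyadic and $C_1$ does not depend on $\epsilon$.

\emph{Step 4: induction.} We show that $\beta(\Lambda)\le2C_1\Lambda^{-1/2}$. For $\Lambda\le M_0^2$ this holds if $\epsilon$ is small. If it holds up to $\Lambda^{1/2}$, then the sum above is at most
\[
\sum_MM\min\big(\epsilon,\,7C_1M^{-1/2}\big)^5\lesssim C_1^2\epsilon^3 .
\]
This is less than $1$ for small $\epsilon$, so the bound holds at $\Lambda$.
\end{proof}

We now fix $\epsilon$. Remark \ref{fsp}, applied at time $R/4$, gives the following.

\begin{cor}\label{tail}
For large $R$, in the region $\{|x|\ge\max(R,t),\ t\ge-R/2\}$, the solution $v_n$ coincides with a small solution of size $O(R^{-1/2})+o(1)$. The same holds with time reversed. In particular,
\begin{equation}\label{tail0}
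\limsup_n\ \sup_{|t|\le1}\int_{|x|>R}\Big(e[v_n]+\frac{v_n^2}{|x|^2}\Big)dx\lesssim\frac1R ,
\end{equation}
and $\cV$ has total energy-momentum $m\xi$.
\end{cor}

\begin{lem}\label{blowdown}
Let $\mathcal W$ be a limit point of $\cV^\rho$ on $t>0$, as $\rho\to\infty$. Then $\mathcal W\in\cX$ and $\cM(\mathcal W)\ge m$. The same holds with time reversed.
\end{lem}

\begin{proof}
The particle is invariant under dilations. So there are scales $1\ll r_n'\ll T_n$ such that $v_n^{r_n'}$ converges to it. Let $\cV^{s_j}\to\mathcal W$, with $s_j\to\infty$. Choose $n_j$ so large that $v_{n_j}^{s_j}\to\mathcal W$ and $s_j\le r_{n_j}'$. By \eqref{tail0}, we can also arrange that $\int_{|x|^2>s_j}e[v_{n_j}](0)\to0$. Now apply Proposition \ref{neck}.
\end{proof}

\section{Rigidity Theorem. Part 2: Two light cones and the end of the proof}

Let $\mathcal G=G(\xi,\xi)$ and $\mathcal K$ be the weak limits of $(\dd_\xi v_n)^2$ and $(\Gamma v_n)^2$.

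\begin{lem}\label{two}
We have $\mathcal G(\R^{1+3})<\infty$, and $\mathcal K(B(0,R))\lesssim R^2$ for large $R$.
\end{lem}

\begin{proof}
Let $R$ be large, $X_\pm=X\pm R\xi$ and $\tau_\pm=\sqrt{-X_\pm\cdot X_\pm}$. Let $J_\pm$ be the current \eqref{J} for $v=v_n$, with $X$ replaced by $X_\pm$. Put $P_\pm=J_\pm\mp\T\xi$. Then
\[
\dv P_\pm=D_\pm:=\tau_\pm^{-3}\,(\Gamma v\pm R\,\dd_\xi v)^2 .
\]
Let $0\le\varphi(t)\le1$ be smooth, equal to $0$ for $t\le-1$ and to $1$ for $t\ge1$. Let $0\le\chi\le1$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $c=\gamma(1-|\ell|)/4$ and $\chi_\pm=\chi((|x|\mp t)/cR)$. On the support of $\varphi\chi_+$ we have
\[
\tau_+^2\approx(t+R)(|\sigma|+R),\qquad\sigma=t-|x|,
\]
and symmetrically for $\tau_-$.

For $\rho\gg R$, we integrate the divergence of the compactly supported field
\[
\big(1-\Psi(|t|/\rho)\big)\big(\varphi\chi_+P_++(1-\varphi)\chi_-P_-\big).
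\]
We let $n\to\infty$, and then $\rho\to\infty$ along a sequence for which $\cV^\rho$ converges. There are three kinds of error terms.

\emph{The derivative of $\Psi$.} For $t>0$, the error is $\iint\rho^{-1}\psi(t/\rho)\chi_+P_+^0$. By Corollary \ref{tail}, the part coming from $-\T\xi$ tends to $-m\,\xi\cdot\xi=m$.

For the part coming from $J_+$, consider a shell $a\le\sigma\le2a$ with $R\le a\ll\rho$, or the shell $-2cR\le\sigma\le R$, for which we put $a=R$. By Proposition \ref{decay}, $\int e[v]\lesssim a/\rho$ on the shell. The trace inequality $\int_{|x|=r}v^2\le r\int_{|x|>r}|\nabla v|^2$ then gives $\int v^2\lesssim a^2$ on it. As $\tau_+\approx(a\rho)^{1/2}$, the shell contributes $O((a/\rho)^{1/2})$. So $\{\sigma\le\kappa\rho\}$ contributes $O(\kappa^{1/2})$. Away from the cone, the rescaled coefficients of $J_+$ converge to those of $J$.

The whole error thus tends to $m-\cM(\mathcal W)$, which is nonpositive by Lemma \ref{blowdown}. The same holds for $t<0$.

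\emph{The derivative of $\varphi$.} This term lives in $|t|\le1$ and involves $\chi_+P_+-\chi_-P_-$. Let $F(Z)=Z/\sqrt{-Z\cdot Z}$. For $|x|\le cR/2$, the tensor $\T$ is applied in $P_+-P_-$ to the vector
\[
F(\xi+X/R)+F(\xi-X/R)-2F(\xi)=O(|X|^2/R^2).
\]
Also $\tau_+^{-1}-\tau_-^{-1}=O(|X|/R^2)$ and $X_\pm/\tau_\pm^3=O(R^{-2})$. For $|x|\ge cR/2$, each of $\chi_\pm P_\pm$ is $O(e[v]+v^2/|x|^2)$. By \eqref{tail0}, the error is at most
\[
C\iint_{|t|\le1}\min\Big(1,\frac{1+|x|^2}{R^2}\Big)\Big(e[v]+\frac{v^2}{|x|^2}\Big)\lesssim\frac1R .
\]

\emph{The derivatives of $\chi_\pm$.} For $\chi_+$, this term is bounded by an average of $\int|P_+\cdot L|\,dx$ over the cones $|x|=t+a$, $t\ge-1$, with $cR\le a\le2cR$. For any vector $Y$, the expression $\T(Y,L)$ only involves $Lv$, $\nabla^\perp v$ and $v^6$. On these cones $\tau_+^2\approx R|x|$ and $X_+\cdot L=O(R)$. Hence
\[
|P_+\cdot L|\lesssim(|x|/R)^{1/2}\big(|Lv|^2+|\nabla^\perp v|^2+v^6+v^2/|x|^2\big).
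\]
By Corollary \ref{tail} and Remark \ref{small}, the integral of the bracket over the part $|x|\ge M$ of the cone is $O(1/M)+o(1)$. Summing over dyadic $M\gtrsim R$, we get $O(1/R)$. The term with $\chi_-$ is symmetric.

We conclude that the weak limit of $\varphi\chi_+D_++(1-\varphi)\chi_-D_-$ has total mass $O(1/R)$. On a ball $B(0,c'R)$ with $c'$ small, $\chi_\pm=1$ and $\tau_\pm\approx R$. So
\[
\limsup_n\iint_{B(0,c'R)}\varphi\,(\Gamma v_n+R\dd_\xi v_n)^2+(1-\varphi)(\Gamma v_n-R\dd_\xi v_n)^2\lesssim R^2 .
\]
Divide by $R^2$ and let $R\to\infty$ on a fixed compact set. This gives the bound on $\mathcal G$. The bound on $\mathcal K$ then follows from the triangle inequality.
\end{proof}

\begin{prop}\label{zero}
We have $\mathcal G=0$.
\end{prop}

\begin{proof}
Let $s=-\xi\cdot X$ and $y=X-s\xi$, and write $|y|^2=y\cdot y$. Fix a large $N$, and test \eqref{vir} against $f=\chi(|s|/\rho)\,\chi(|y|/N\rho)$.

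Up to sign, the component along $\xi$ of the current in \eqref{vir} is $\dd_\xi v\,(\Gamma v-s\,\dd_\xi v)$. By Lemma \ref{two} and the Cauchy--Schwarz inequality, the term with the $s$-derivative of $f$ is at most
\[
\rho^{-1}\,\mathcal G(\{|s|\ge\rho\})^{1/2}\,C_N\rho ,
\]
which tends to $0$ as $\rho\to\infty$.

The term with the $y$-derivative is bounded by the integral of $e[v]+v^2/|x|^2$ over $\{|s|\le2\rho,\ N\rho\le|y|\le2N\rho\}$. On this set $|x|-|t|\gtrsim N\rho$. By \eqref{tail0} and Remarks \ref{small} and \ref{fsp}, each hyperplane $s=\text{const}$ contributes $O(1/N\rho)$. So this term is $O(1/N)$.

Thus $\mathcal G(\R^{1+3})\lesssim1/N$ for every large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Recall that $m\ge m_0$. We argue by induction on the integer part of $m/m_0$, for all $A$ at once. If $\la_n/\rho_n$ is bounded below along a subsequence, the limit of $u_n^{\la_n}$ is a dilate of $\cV$, and Proposition \ref{zero} gives the result. So assume that $\la_n\ll\rho_n=r_n$.

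By Propositions \ref{zero} and \ref{dust}, $\cV$ consists of a solitary wave, possibly zero, and finitely many particles, all with velocity $\xi$. By Corollary \ref{tail}, their masses add up to $m$. If no particle passes through the origin, then $u_n^{\la_n}$ converges to zero by Remark \ref{reg} ii). Otherwise, let $m'$ be the mass of the particle through the origin.

Assume that this particle is all of $\cV$. Then Remark \ref{reg} iii) and \eqref{tail0} show that \eqref{conf} holds with $r=r_n/2$ for large $n$. This contradicts the definition of $r_n$. Hence $m'\le m-m_0$.

Choose $\delta_n\to0$ so slowly that $\delta_n\gg\la_n/\rho_n$ and that $v_n^{\delta_n}$ converges to the particle of mass $m'$. The induction hypothesis, applied to this sequence at the scale $\la_n/(\rho_n\delta_n)$, completes the proof.
\end{proof}

\section{Main Theorem}

\begin{proof}[Proof of Theorem \ref{main}]
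If the theorem fails, there are solutions $u_n$, bounded by $A$, with sets of $\eps$-active frames at mutual distances at least $1$ whose cardinalities tend to infinity.

\emph{Step 1: a lacunary chain.} For given $K$ and $M\ge1$, any large enough finite subset of $\R^5$ contains points $p_*,p_1,\dots,p_K$ with $|p_{j+1}-p_*|\ge M|p_j-p_*|>0$. Indeed, if the set has diameter $D$, split it into $C(M)$ pieces of diameter at most $D/4M$. Keep the most populated piece, and mark a point of the set at distance at least $D/4$ from it. Repeat this $K$ times, and take $p_*$ in the last piece.

We apply this to our frames, with $K,M\to\infty$ slowly, and translate so that $p_*=(0,\la_*)$. Since the frames are separated, $|p_j-p_*|\gtrsim\max(\la_j,\la_*)$. So for $j\ge2$ the distance $|p_j-p_*|$ is comparable to $r_j=|X_j|+\la_j$. After reversing time if necessary, half of these frames have $t_j\ge0$. We divide them into many long consecutive blocks. Since $\int e[u_n](0)\le C$, the annulus spanned by one of the blocks carries little of this integral. After relabelling, we have $\eps$-active frames $p_{n,j}$, $0\le j\le K_n\to\infty$, such that
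\[
t_{n,j}\ge0,\qquad \min_j\frac{r_{n,j+1}}{r_{n,j}}\to\infty,\qquad
\int_{r_{n,0}<|x|<r_{n,K_n}}e[u_n](0)\to0 .
\]

We will use the following observation twice.
\begin{itemize}
\item[$(*)$] Let $w_n$ be solutions bounded by $A$, with $\int e[w_n](0)\to0$ on compact subsets of $\R^3\setminus\{0\}$. If $|X_n|+\la_n=1$ and $t_n\to0$, then $\vec w_n[X_n,\la_n]\rightharpoonup0$.
\end{itemize}
Indeed, if $\la_n\to0$ this follows from Remark \ref{fsp}. If $\la_n$ is bounded below, it follows from $\vec w_n(0)\rightharpoonup0$ and the weak equicontinuity of $\vec w_n$.

By $(*)$, $\liminf_nt_{n,j}/r_{n,j}>0$ for each $j\ge1$. In particular, $u_n$ exists for a time much longer than $r_{n,j}$.

\emph{Step 2: a self-similar limit.} Along a diagonal subsequence, $u_n^{r_{n,j}}\to\cU_j\in\cX$ for every $j\ge1$. By Proposition \ref{neck},
\[
\sup_{r>0}\cM(\cU_{j+1}^r)\le\inf_{r>0}\cM(\cU_j^r).
\]
Since $\cM$ is bounded, the oscillation of $r\mapsto\cM(\cU_j^r)$ tends to $0$ as $j\to\infty$. Let $\cU$ be a limit point of the $\cU_j$. By continuity, $\cM(\cU^r)$ is constant. By Proposition \ref{mass} iii), $U=0$, and in the open cone $\cU$ is a finite sum of particles.

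A second diagonal argument gives rescaled solutions $w_n\to\cU$, whose data are as in $(*)$, with $\eps$-active frames $(X_n,\la_n)$ such that $t_n\ge0$ and $|X_n|+\la_n=1$. We may assume that $(X_n,\la_n)\to(X,\la)$, with $X=(t,x)$.

\emph{Step 3: the contradiction.} We show that $\vec w_n[X_n,\la_n]$ has a weak limit point in $\cS_A$, which is impossible for $\eps$-active frames. The weak limit is zero in each of the following cases:
\begin{itemize}
\item $t=0$, by $(*)$;
\item $t>0$ and $\la>0$, since $U=0$;
\item $\la=0$ and $|x|\ge t>0$, by Lemma \ref{null};
\item $\la=0$, $|x|<t$ and $X$ is not on a particle, by Remark \ref{reg} ii).
\end{itemize}
In the remaining case $\la=0$ and $X$ lies on a particle. Choose $\delta_n\to0$ so slowly that $\delta_n\gg\la_n+|X_n-X|$ and that $\delta_n^{1/2}w_n(X_n+\delta_n\cdot)$ converges to this particle. Theorem \ref{rigid}, at the scale $\la_n/\delta_n$, shows that every weak limit point is the data of a solitary wave. Its norm is at most $A$, so it belongs to $\cS_A$.
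\end{proof}

\begin{proof}[Proof of Theorem \ref{coll}]
For $\|\vec f\|_\cH\le A$, let $\alpha(\vec f)$ be the supremum of $\operatorname{dist}_w(\cdot,\cS_A)$ over all translates and dilates of $\vec f$. We claim that $\alpha(\vec f_n)\to0$ if and only if $d(\vec f_n)\to0$.

If $\alpha(\vec f_n)\to0$, all the profiles lie in $\cS_A$, and Remark \ref{prof} gives $d(\vec f_n)\to0$. Conversely, assume that $d(\vec f_n)\to0$, and apply any translations and dilations. The approximating sums have boundedly many nonzero terms. Along a subsequence each term converges weakly to an element of $\cS_A$. By Fatou's lemma, the product of any two of these limits vanishes. By analyticity, at most one of them is nonzero. So every weak limit of the sequence lies in $\cS_A$, and the claim follows.

Hence there are $\eps',\delta>0$ such that $d\ge\eps$ implies $\alpha>2\eps'$, and $d\le\delta$ implies $\alpha<\eps'$. The map $p\mapsto\vec u[p]$ is uniformly continuous from the hyperbolic metric to $\|\cdot\|_w$, with a modulus depending only on $A$. By Theorem \ref{main}, we can cover the $2\eps'$-active frames by $C$ small balls in which every frame is $\eps'$-active.

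At each time $b_i$ there is a $2\eps'$-active frame. If those at times $b_i<b_j$ were in the same ball, that ball would contain a frame at time $a_j$, which is impossible. Hence $K\le C$.
\end{proof}

We end with two consequences. The first says that the scattering norm can only be large because of time spent near solitary waves.

\begin{cor}\label{S}
For each $A$ there is $c>0$ such that the following holds for $0<\eps\le c$ and all solutions $u$ bounded by $A$. Let $N_\eps(u)$ be the least number of unit balls needed to cover the frames $p$ for which $\|\vec u[p]-\vec S\|_w<\eps$ for some $\vec S\in\cS_A$ with $\|\vec S\|_w\ge c$. Then
\[
\iint_{I\times\R^3}u^8\le C(A,\eps)+C(A)\,N_\eps(u).
\]
\end{cor}

\begin{proof}
Consider disjoint intervals $I_k$ on which the $L^8_{t,x}$ norm equals a small number depending on $A$. On each of them $\|u\|_{L^5L^{10}}\lesssim1$, by \cite[Section 2]{KM}. By Bernstein's inequality, the frequencies below $N$ contribute $O((N|I_k|)^{1/8})$ to the $L^8_{t,x}$ norm. Take $N$ dyadic and comparable to a small multiple of $|I_k|^{-1}$. Interpolating between $L^5L^{10}$ and $L^\infty L^6$, we find $t_k\in I_k$ at which the frequencies above $N$ have $L^6$ norm $\gtrsim1$.

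The refined Sobolev inequality \cite{Ge} then gives a frame $p_k$ at time $t_k$, with $\la_k\lesssim|I_k|$ and $\|\vec u[p_k]\|_w\ge2c$, where $c=c(A)$. A unit ball contains $O(1)$ of these frames. Each of them is either $\eps$-active or is covered by the balls counted in $N_\eps(u)$. Theorem \ref{main} now bounds the number of intervals.
\end{proof}

\begin{rem}
Assume that $E\le(1-\delta)E(W,0)$ and $\|\nabla u(0)\|_2<\|\nabla W\|_2$. By the variational estimates of \cite[Section 3]{KM}, such solutions are uniformly bounded, and weak limits of $\vec u[p]$ have energy at most $(1-\delta)m_0$. So $N_\eps(u)=0$ for $\eps=\eps(\delta)$, and Corollary \ref{S} gives back the uniform bound of \cite{KM}.
\end{rem}

\begin{cor}\label{res}
Let $u$ be bounded by $A$ on $[0,T_+)$. If $T_+=\infty$, then $d(\vec u(t))\to0$ as $t\to\infty$. If $T_+<\infty$, then $\vec u(t)$ has a weak limit $\vec u_*$, and $d(\vec u(t)-\vec u_*)\to0$ as $t\to T_+$.
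\end{cor}

\begin{proof}
For each $\eps$, the $\eps$-active frames lie in finitely many unit balls. So their times are bounded above, and their scales are bounded below. If $T_+=\infty$, the first fact gives $\alpha(\vec u(t))\to0$, and hence the result.

If $T_+<\infty$, the equation gives $\|\vec u(t)-\vec u_*\|_{L^2\times\dot H^{-1}}\lesssim T_+-t$. So, for any $t_n\to T_+$, the nonzero profiles of $\vec u(t_n)-\vec u_*$ have scales tending to $0$. They are therefore profiles of $\vec u(t_n)$, and by the second fact they lie in $\cS_A$. Remark \ref{prof} completes the proof.
\end{proof}

For $T_+=\infty$, a stronger statement, in the energy norm, is proved in \cite{CHS2}. For $T_+<\infty$, the decomposition in \cite{DJKM} is in the energy norm, but along one sequence of times only.

\end{document}
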